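\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathscr A}
\newcommand{\F}{\mathscr F}
\newcommand{\E}{\mathscr E}
\newcommand{\X}{\mathfrak X}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\eps}{\varepsilon}

\title[Invariant subspaces for non-reflexive and non-normable spaces]{Invariant subspaces for non-reflexive Banach spaces and non-normable Fr\'echet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every separable non-reflexive Banach space isomorphic to its square carries a quasinilpotent operator with no non-trivial closed invariant subspace, and even with no non-trivial closed invariant cone. The space need not have a basis or the approximation property, and it need not contain any classical space. The result follows from an algebraic criterion, valid for Fr\'echet spaces, in which non-reflexivity and non-normability play the same role. The criterion also shows that a Fr\'echet--Schwartz space with a Schauder basis and a continuous norm can satisfy the Invariant Subspace Property only if it is nuclear.
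\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(X,(p_k)_k)$ is a separable infinite-dimensional Fr\'echet space over $\K=\mathbb R$ or $\mathbb C$, and $(p_k)_{k\ge1}$ is a non-decreasing sequence of seminorms defining its topology. For a Banach space we take $p_k=\|\cdot\|$ for all $k$. The algebra of continuous operators on $X$ is denoted by $L(X)$. A \emph{cone} is a set stable under multiplication by positive scalars. It need not be convex.

\begin{definition}
Let $T\in L(X)$.
\begin{itemize}
\item A \emph{non-trivial invariant subspace} (resp.\ \emph{cone}, \emph{subset}) of $T$ is a closed subspace (resp.\ cone, subset) $M\neq X$ which contains a non-zero vector and satisfies $TM\subset M$.
\item The space $X$ satisfies the \emph{Invariant Subspace Property} if each operator in $L(X)$ has a non-trivial invariant subspace.
\end{itemize}
\end{definition}

Thus $T$ has no non-trivial invariant cone exactly when $\{\lambda T^nx:\lambda>0,\ n\ge0\}$ is dense for every $x\ne0$. Such an operator has no non-trivial invariant subspace. We are interested in the question, studied by Menet in \cite{Menet1}, of deciding which spaces satisfy the Invariant Subspace Property.

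The first Banach spaces without this property were found by Enflo \cite{Enflo} and Read \cite{Read1}. Read went on to treat $\ell_1$ and $c_0$ \cite{Read2,Read4}. On $\ell_1$ he also obtained examples without non-trivial invariant subset \cite{Read3} and quasinilpotent examples \cite{Read5}. Grivaux and Roginskaya \cite{GR} extended his method to separable spaces containing a complemented $\ell_p$-sum or $c_0$-sum of infinitely many copies of a non-reflexive space with a Schauder basis. A different method has recently given counterexamples on Hilbert space \cite{Claude} (see also \cite{Badea,Tao}) and on $L^p$ for $1<p<\infty$ \cite{MG}. In all these results, the estimates depend on the particular form of the norm. In the opposite direction, the spaces of Argyros and Haydon \cite{AH} and of Argyros and Motakis \cite{AM} have very few operators and satisfy the Invariant Subspace Property.

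Among non-normable spaces, Atzmon \cite{Atzmon} gave the first counterexample, and Goli\'nski \cite{Gol1,Gol2} treated $H(\mathbb C)$, $s$ and other K\"othe spaces. Menet \cite{Menet1} found conditions on a Schauder basis which yield an operator without non-trivial invariant subset. For spaces without continuous norm we refer to \cite{Menet1,GP,Menet2}.

Our main result shows that, for a non-reflexive Banach space, a purely algebraic condition on $L(X)$ is enough. It requires no further information on the norm.

\begin{theorem}\label{banach}
Let $X$ be a separable Banach space isomorphic to $X\oplus Y$ for some non-reflexive Banach space $Y$. Then $X$ carries a quasinilpotent operator without non-trivial invariant cone.

In particular, no separable non-reflexive Banach space isomorphic to its square satisfies the Invariant Subspace Property.
\end{theorem}

The hypothesis passes from a complemented subspace to the whole space, so it holds for all the spaces of \cite{GR} mentioned above. In the non-normable setting, the same construction gives the following.

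\begin{theorem}\label{schwartz}
Every non-nuclear Fr\'echet--Schwartz space with a Schauder basis and a continuous norm carries an operator without non-trivial invariant cone.
\end{theorem}

Both theorems follow from one criterion, Theorem~\ref{main}. In the Banach case, the operator is a limit of nilpotent operators whose second adjoints have larger and larger finite-dimensional invariant subspaces $Z_n\subset X^{**}$ with $Z_n\cap X=\{0\}$. Once $Z_n$ has been created, all later perturbations vanish on it. Vectors of $X$ which imitate vectors of $Z_n$ are the targets for the orbits, and functionals vanishing on $Z_n$ detect the vector whose orbit we follow.

Several ingredients have earlier sources. The use of a hierarchy of targets, in which a vector that escapes one test is detected by another, is modelled on Read's constructions \cite{Read2,Read5}. The role of non-reflexivity in those constructions was brought out in \cite{GR}. Lemma~\ref{virtual} is a form of Helly's lemma and of James's criterion for weak compactness \cite{James}. Limits of nilpotent operators joined by weak couplings are also used in \cite{Claude,Badea}. Our method does not apply to reflexive Banach spaces, and it excludes invariant cones but not all invariant subsets.

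Section~\ref{Sec2} contains the criterion and its consequences. The criterion is proved in Section~\ref{Sec3}, and its limits are discussed in Section~\ref{Sec4}.

\section{Spaces not satisfying the Invariant Subspace Property}\label{Sec2}

\subsection{Chains of operators}

Let $U_k=\{x:p_k(x)\le1\}$, and let $X_1^*$ be the space of $p_1$-continuous linear functionals. We write $x\otimes f$ for the operator $y\mapsto f(y)x$, and $fA$ for $f\circ A$.

We call $(p_k)$ \emph{admissible} if $p_1$ is a norm and every $U_k$ is closed for $p_1$. This is automatic for a Banach space. If $X$ has a Schauder basis and $p_1$ is a norm, we may replace $p_k$ by
\begin{equation}\label{renorm}
\sum_n x_ne_n\longmapsto\sup_N\, p_k\Big(\sum_{n\le N}x_ne_n\Big).
\end{equation}
The partial sum operators are equicontinuous, so the topology does not change. The new sequence is admissible, because the coefficient functionals are continuous for its first norm.

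\begin{definition}
An operator $W\in L(X)$ is \emph{small} if, for some $k$, the set $W(U_k)$ is relatively compact in $(X,\sigma(X,X_1^*))$.
\end{definition}

On a Banach space, the small operators are the weakly compact ones. In general, if $p_1$ is a norm, a small operator is \emph{bounded}, that is, it maps some $U_k$ into a bounded set. Indeed, a $\sigma(X,X_1^*)$-compact absolutely convex set is the unit ball of a Banach space, whose inclusion in $X$ is continuous by the closed graph theorem. Finite rank operators are small, and so are sums of small operators.

\begin{definition}
A \emph{chain} on $(X,(p_k)_k)$ is a sequence $(V_i)_{i\ge1}$ in $L(X)$ with the following properties.
\begin{enumerate}[(C1)]
\item $V_iV_j=0$ whenever $j\ne i+1$.
\item There is a non-decreasing map $\kappa:\mathbb N\to\mathbb N$ such that every finite product $W$ of the $V_i$ satisfies
\[
\|W\|_k:=\sup\{p_k(Wx):p_{\kappa(k)}(x)\le1\}<\infty\qquad\text{for all }k.
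\]
\item For every $d\ge1$, there are infinitely many $i$ such that $V_{i+1}\cdots V_{i+d}$ is not small.
\end{enumerate}
\end{definition}

Condition (C2) asks for no uniform bound on the numbers $\|W\|_k$. It always holds on a Banach space.

\begin{theorem}\label{main}
Let $(X,(p_k)_k)$ be a separable Fr\'echet space with $(p_k)$ admissible. If $X$ carries a chain, then there exists $T\in L(X)$ without non-trivial invariant cone. If $X$ is a Banach space, $T$ can be chosen quasinilpotent.
\end{theorem}

We postpone the proof to Section~\ref{Sec3} and first derive the applications.

\subsection{Spaces isomorphic to their square}

\begin{cor}\label{shift}
Let $(p_k)$ be admissible. Let $A,B\in L(X)$ be continuous for each of the norms $p_k$, with $BA=I$. Assume that $\ker B$ is not normable, or that $X$ is a Banach space and $\ker B$ is not reflexive. Then the conclusion of Theorem~\ref{main} holds.
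\end{cor}

\begin{proof}
The operator $E=I-AB$ is a projection onto $\ker B$, and $EA=BE=0$. Hence $EB^iA^jE=\delta_{ij}E$. The operators $V_i=A^{i-1}EB^i$ therefore satisfy (C1), and they satisfy (C2) with $\kappa(k)=k$. Moreover,
\[
B^i\,(V_{i+1}\cdots V_{i+d})\,A^{i+d}=B^i\,(A^iEB^{i+d})\,A^{i+d}=E .
\]
In the first case $E$ is not bounded, and in the second it is not weakly compact. Bounded operators and weakly compact operators both form ideals, so (C3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{banach}]
An isomorphism between $X$ and $X\oplus Y$ gives $A,B\in L(X)$ with $BA=I$ and $\ker B$ isomorphic to $Y$. Apply Corollary~\ref{shift}.
\end{proof}

\begin{example}
Let $Y$ be any separable non-reflexive Banach space, and let $X$ be the sum of infinitely many copies of $Y$ with respect to a $1$-unconditional basis that is equivalent to its shift. Then Theorem~\ref{banach} applies to $X$. If we use the basis of Tsirelson's space \cite{CS} and take for $Y$ the Argyros--Haydon space, then $X$ contains neither $c_0$ nor any $\ell_p$. We may also take $Y$ without the approximation property.
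\end{example}

\begin{example}
The spaces $\ell_{p+}=\bigcap_{q>p}\ell_q$ for $1\le p<\infty$ and $L^{p-}=\bigcap_{1\le q<p}L^q(0,1)$ for $1<p\le\infty$ carry operators without non-trivial invariant cone. Their natural norms are admissible by Fatou's lemma. Corollary~\ref{shift} applies with $Bx=(x_{2n})_n$ and $Bx(t)=x(t/2)$ respectively, and with the obvious right inverses.
\end{example}

\subsection{Non-normable spaces with a Schauder basis}

\begin{cor}\label{diverge}
Let $(X,(p_k)_k)$ be a Fr\'echet--Schwartz space with a Schauder basis $(e_n)$, where $p_1$ is a norm. Assume that there exist $k_0$ and $\theta>0$ such that
\begin{equation}\label{div}
\sum_n\Big(\frac{p_{k_0}(e_n)}{p_k(e_n)}\Big)^{\theta}=\infty\qquad\text{for every }k .
\end{equation}
Then $X$ carries an operator without non-trivial invariant cone.
\end{cor}

\begin{proof}
We use the norms \eqref{renorm}. They take the same values on the $e_n$, and they satisfy $|x_n|p_k(e_n)\le2p_k(x)$. Passing to a subsequence of the norms, we may assume that $k_0=1$ and that $U_{k+1}$ is precompact for $p_k$. Applied to the vectors $e_n/p_{k+1}(e_n)$, precompactness gives $p_k(e_n)/p_{k+1}(e_n)\to0$.

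Given $s$, sort the indices $n$ into classes according to the integer parts of $\log(p_k(e_n)/p_1(e_n))$ for $k\le s$. At most $(t+1)^s$ classes have their last integer part equal to $t$, and $\sum_t(t+1)^se^{-\theta t}<\infty$. By \eqref{div}, the sizes of the classes are unbounded, even after finitely many indices are removed.

Let $(d(s))_{s\ge1}$ take each positive integer value infinitely often. We can choose multiples $u_{s,i}$, for $s\ge1$ and $0\le i\le d(s)$, of pairwise distinct basis vectors so that $p_1(u_{s,i})=1$ and
\[
p_k(u_{s,i})\le e\,p_k(u_{s,j})\le e\,2^{-s}p_{k+1}(u_{s,j})\qquad(k\le s,\ 0\le i,j\le d(s)).
\]
Let $u_{s,i}^*$ be the corresponding coefficient functionals, and put $\kappa(k)=k+1$. Then $\|u_{s,i}\otimes u_{s,j}^*\|_k\le2e\,2^{-s}$ for $s\ge k$. Hence the operators
\[
E^d_{ij}=\sum_{s:\,d(s)=d}u_{s,i}\otimes u_{s,j}^*\qquad(0\le i,j\le d)
\]
satisfy $\|E^d_{ij}\|_k<\infty$ for all $k$. They multiply like matrix units, and products with different superscripts vanish. None of them is bounded. Otherwise some projection $E^d_{00}$ would be bounded, and the Schwartz space $X$ would have an infinite-dimensional normable subspace. Listing $E^d_{01},E^d_{12},\dots,E^d_{d-1,d}$ for $d=1,2,\dots$, we obtain a chain.
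\end{proof}

\begin{proof}[Proof of Theorem~\ref{schwartz}]
If \eqref{div} fails for $\theta=1$ and every $k_0$, then the expansion $x=\sum x_ne_n$ shows that $X$ is nuclear.
\end{proof}

Let $\alpha=(\alpha_n)$ be a non-decreasing sequence of non-negative numbers tending to infinity, and let $r\in\mathbb R\cup\{\infty\}$. The power series space $\Lambda_r(\alpha)$ is defined by the norms $p_k(x)=(\sum_n|x_n|^2e^{2t_k\alpha_n})^{1/2}$, where $(t_k)$ increases strictly to $r$.

\begin{cor}\label{power}
If $\liminf_n\alpha_{n+d}/\alpha_n<\infty$ for every $d$, then $\Lambda_r(\alpha)$ carries an operator without non-trivial invariant cone.
\end{cor}

\begin{proof}
Up to a diagonal isomorphism, we may take $t_k=-1/k$ if $r<\infty$ and $t_k=k$ if $r=\infty$. With $(d(s))$ as above, choose disjoint intervals $[n_s,n_s+d(s)]$ and constants $c_d$ such that $\alpha_{n_s+d(s)}\le c_{d(s)}\alpha_{n_s}$. Let $u_{s,0},\dots,u_{s,d(s)}$ be the unit vectors of the $s$-th interval, in increasing order if $r=\infty$ and in decreasing order if $r<\infty$. Define $E^d_{ij}$ as before.

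For $i<j$, this operator is a contraction for every $p_k$. It is not bounded, since for $l>kc_d$ the ratio $p_l(u_{s,i})/p_k(u_{s,j})$ tends to infinity along $\{s:d(s)=d\}$. The same listing thus gives a chain.
\end{proof}

For $r<\infty$, the absence of invariant subspaces was known for nuclear spaces with $\sup_n(\alpha_{n+1}-\alpha_n)<\infty$ \cite{Gol1}. Corollary~\ref{power} needs no nuclearity and even allows $\alpha_n=2^n$.

\section{Proof of Theorem~\ref{main}}\label{Sec3}

We fix an admissible sequence $(p_k)$, a chain $(V_i)$ and a map $\kappa$ as in (C2).

\subsection{Vectors outside $X$}

Let $\F$ be the linear span of the functionals $\varphi$ and $\varphi W$, where $\varphi\in X_1^*$ and $W$ is a product of the $V_i$. Every $f\in\F$ is continuous for $p_{\kappa(1)}$. For $k\ge\kappa(1)$, the formula $p_k^*(f)=\sup_{U_k}|f|$ thus defines a norm on $\F$. By admissibility and the bipolar theorem,
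\begin{equation}\label{norming}
p_k(x)=\sup\{|f(x)|:f\in\F,\ p_k^*(f)\le1\}.
\end{equation}

Let $X\otimes\F$ be the span of the operators $x\otimes f$ with $x\in X$ and $f\in\F$. Let $\A$ be the span of $X\otimes\F$ and of the non-empty products of the $V_i$. Then $\A$ is an algebra, $fA\in\F$ for $f\in\F$ and $A\in\A$, and $\|A\|_k<\infty$ for all $A\in\A$ and all $k$.

Let $\X$ be the algebraic dual of $\F$, with the topology of pointwise convergence. We write $f(z)$ for the value of $z\in\X$ at $f\in\F$, and we regard $X$ as a subspace of $\X$. The closure of a set $B$ in $\X$ is denoted by $\overline B$. The formula $f(Az)=(fA)(z)$ extends the action of $\A$ to an action on $\X$ by continuous maps. Operators in $X\otimes\F$ map $\X$ into $X$. We put
\[
\X_0=X+\spn\{Az:A\in\A,\ z\in\X\}.
\]

\begin{lemma}\label{virtual}
Let $B$ be an absolutely convex neighbourhood of $0$ in $X$.
\begin{enumerate}[\upshape(a)]
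\item If $W\in\A$ is not small, there exists $\omega\in\overline B$ with $W\omega\notin X$.
\item If $z\in\overline B$ and $\Phi$ is a finite-dimensional subspace of $\F$, there exists $x\in2B$ with $f(x)=f(z)$ for all $f\in\Phi$.
\item If $\zeta\in\X\setminus X$, there is a set $\E\subset\F$, equicontinuous on $X$, with the following property. For every finite set $E\subset X$, some $f\in\E$ satisfies $f(\zeta)=1$ and vanishes on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $k\ge\kappa(1)$ and $\delta>0$ with $\delta U_k\subset B$. The set $\overline{\delta U_k}$ is compact by Tychonoff's theorem, and so is its image under $W$. If this image were contained in $X$, then $W$ would be small.

(b) The natural map $X\to\Phi^*$ is onto. The image of $B$ is therefore an absolutely convex neighbourhood of $0$, and its closure is contained in the image of $2B$.

(c) Suppose that none of the sets $\{f\in\F:p_k^*(f)\le k\}$, $k\ge\kappa(1)$, has this property. Then for each such $k$ there is a finite-dimensional subspace $E_k\subset X$ such that $|f(\zeta)|\le p_k^*(f)/k$ for all $f\in\F\cap E_k^\perp$. Extend the restriction of $\zeta$ to this subspace by the Hahn--Banach theorem. The difference between $\zeta$ and the extension vanishes on $\F\cap E_k^\perp$, so it is a vector $x_k\in E_k$. Thus
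\[
|f(\zeta-x_k)|\le p_k^*(f)/k\qquad(f\in\F).
\]
By \eqref{norming}, $p_k(x_k-x_l)\le2/k$ for $l\ge k$. Hence $(x_k)$ converges in $X$. Its limit must be $\zeta$, which is a contradiction.
\end{proof}

The next lemma supplies operators and vectors which do not interact with what has already been built.

\begin{lemma}\label{fresh}
Let $\A_0\subset\A$, $F\subset\F$ and $E\subset\X_0$ be finite sets.
\begin{enumerate}[\upshape(a)]
\item For every $d\ge1$ there exist $W_0,\dots,W_d\in\A$ such that $W_iW_j=0$ for $j\ne i+1$, the product $W_0\cdots W_d$ is not small, and
\[
AW_i=W_iA=0,\quad fW_i=0,\quad W_iz=0\qquad(A\in\A_0,\ f\in F,\ z\in E).
\]
\item For every $L\ge1$ there exist $u_1,\dots,u_L\in X$ and $u_1^*,\dots,u_L^*\in\F$ such that $u_i^*(u_j)=\delta_{ij}$ and
\[
Au_i=0,\quad u_i^*A=0,\quad f(u_i)=0,\quad u_i^*(z)=0\qquad(A\in\A_0,\ f\in F,\ z\in E).
\]
\end{enumerate}
\end{lemma}

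\begin{proof}
(a) By (C1), there is $l_0$ such that for $j\ge l_0$ we have $AV_j,V_jA\in X\otimes\F$ for all $A\in\A_0$, and $V_jz\in X$ for all $z\in E$. By (C3), we can choose $l\ge l_0$ such that $V_l\cdots V_{l+2d+1}$ is not small.

Let $j$ range over $[l,l+2d+1]$. Let $E_0\subset X$ be the finite-dimensional space spanned by the vectors $V_jz$ and the ranges of the $V_jA$. Let $F_0\subset\F$ be a finite-dimensional space which contains the functionals $fV_j$ for $f\in F$, and such that $AV_j\in X\otimes F_0$ for $A\in\A_0$. There are $P,P'\in X\otimes\F$ with $Px=x$ for $x\in E_0$ and $fP'=f$ for $f\in F_0$. Put
\[
W_i=V_{l+2i}(I-P')(I-P)V_{l+2i+1}\qquad(0\le i\le d).
\]
The operator $(I-P')(I-P)$ vanishes on $E_0$, and its range is annihilated by $F_0$. This gives the displayed identities. The relations $W_iW_j=0$ follow from (C1). Finally, $W_0\cdots W_d$ differs from $V_l\cdots V_{l+2d+1}$ by an operator of finite rank.

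(b) Apply (a) with $d=1$. Since $W_0W_1$ has infinite rank, there are $x_j\in X$ and $\varphi_i\in X_1^*$ with $\varphi_i(W_0W_1x_j)=\delta_{ij}$. Take $u_j=W_1x_j$ and $u_i^*=\varphi_iW_0$.
\end{proof}

We call the pairs $(u_i,u_i^*)$ in (b) \emph{links relative to} $\A_0$, $F$ and $E$. In both parts of the lemma, $E$ may also be a finite-dimensional subspace of $\X_0$.

\subsection{Perturbations}

Starting from $0$, we shall change the operator by an infinite sequence of \emph{moves}. A move replaces the current operator $T\in\A$ by $T+\eps N$, where $N\in\A$ is chosen first and $\eps>0$ afterwards. Between two moves we may impose finitely many \emph{requirements}. A requirement is a strict inequality
\[
\|\lambda T^L-G\|_k<\delta\qquad(\lambda,\delta>0,\ L,k\ge1,\ G\in\A)
\]
that holds for the current operator.

\begin{lemma}[Limit]\label{limit}
The numbers $\eps$ can be chosen, one after the other, so that the operators converge pointwise to an operator $T_\infty\in L(X)$ satisfying all the requirements.
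\end{lemma}

\begin{proof}
When a requirement is imposed, let $2\gamma$ be the difference between its two sides. At the $s$-th move, we choose $\eps$ so small that $\|\eps N\|_k\le2^{-s}$ for $k\le s$, and that
\[
\|\lambda(T+\eps N)^L-\lambda T^L\|_k\le2^{-s}\gamma
\]
for each earlier requirement, with its own $\lambda,L,k,\gamma$. This is possible because $(T+\eps N)^L-T^L$ is a polynomial in $\eps$ with coefficients in $\A$ and no constant term.

The operators then converge pointwise. By the Banach--Steinhaus theorem they are equicontinuous. Hence the limit is continuous, and their $L$-th powers converge pointwise to $T_\infty^L$. Summing the displayed estimates finishes the proof.
\end{proof}

From now on, each $\eps$ is chosen in this way. The following move turns a power of the operator into a prescribed operator of finite rank.

\begin{lemma}\label{corner}
Let $T\in\A$, $w\in X$, $f\in\F$ and $d,L\ge1$ satisfy
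\[
T^L=0,\qquad T^dw=0,\qquad fT^d=0,\qquad f(T^iw)=0\quad(i\ge0).
\]
Let $(u_i,u_i^*)_{1\le i\le L}$ be links relative to $T$, $f$ and $w$. Put $u_0^*=f$, $u_{L+1}=w$ and
\[
N=\sum_{i=0}^Lu_{i+1}\otimes u_i^* .
\]
Then, for every $\eps>0$, the operator $T+\eps N$ is nilpotent, $f(T+\eps N)^i=fT^i$ for all $i\ge0$, and
\[
(T+\eps N)^{L+d}=\eps^{L+1}\sum_{a+b=d-1}T^aw\otimes fT^b .
\]
\end{lemma}

\begin{proof}
We have $fT^jN=0$ for all $j\ge0$, which gives the assertion on $f$. For $j\ge1$ we have $T^jN=T^jw\otimes u_L^*$ and $NT^jw=0$, so $NT^jN=0$. Moreover, $u_i^*(u_j)=\delta_{ij}$ for $0\le i\le L$ and $1\le j\le L+1$. It follows that, for $n\ge L$,
\[
(T+\eps N)^n=\sum_{\substack{a+b+c=n\\ 1\le c\le L+1}}\eps^c\sum_{i=0}^{L+1-c}T^au_{i+c}\otimes u_i^*T^b .
\]
In a non-zero term we have $a,b\le d-1$. Also $a=0$ unless $i+c=L+1$, and $b=0$ unless $i=0$. So if $c\le L$, one of $a,b$ is zero, and $n\le L+d-1$. For $n=L+d$ only the terms with $c=L+1$ remain, and for $n=L+2d$ none remain.
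\end{proof}

We can now arrange that all the vectors detected by a functional $f$ come close to a target $w$.

\begin{prop}[Reaching a target]\label{catch}
Let the current operator $T\in\A$ be nilpotent. Let $Y\subset X$ and $Z\subset\X_0$ be finite-dimensional subspaces with $TY\subset Y$, and let $F\subset\F$ be finite. Let $w\in Y$, let $f\in\F$ vanish on $Y+Z$, and let $m,n\ge1$ and $\eta>0$.

After finitely many moves and requirements, we obtain a nilpotent operator $T'$ and a finite-dimensional subspace $\Lambda\subset X$ annihilated by $F$, such that:
\begin{enumerate}[\upshape(i)]
\item $T'=T$ on $Z$;
\item $Y+\Lambda$ is invariant under $T'$ and contains $(T'-T)X$;
\item for every $x\in X$ with $p_{\kappa(m)}(x)\le n$ and $|f(x)|\ge\eta$, there exist $\lambda>0$ and $L\ge1$ such that $p_m(\lambda T_\infty^Lx-w)\le1/m$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $d$ with $T^d=0$. Take $2d$ links relative to $T$, $F\cup\{f\}$ and $Y+Z$, and make the move $T_1=T+\eps N$ of Lemma~\ref{corner}. Then $T_1=T$ on $Y+Z$. For $1\le i\le2d$ we have $T_1u_i=\eps u_{i+1}$ and $u_i^*T_1=\eps u_{i-1}^*$. Put
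\[
h=u_d^*,\qquad H=\spn\{T_1^iu_{d+1}:i\ge0\}\subset\spn\{u_{d+1},\dots,u_{2d}\}+Y .
\]
Then $hT_1^d=\eps^df$ and $T_1^du_{d+1}=\eps^dw$. Consequently $hT_1^{2d}=0$ and $T_1^{2d}H=\{0\}$. The functional $h$ vanishes on $H+Z$.

For $c=(c_0,\dots,c_{2d-1})\in\K^{2d}$, let
\[
\Theta_c=\sum_{b=0}^{2d-1}c_bT_1^{2d-1-b}.
\]
If $c_d\ne0$, then $\Theta_c=T_1^aq(T_1)$ with $a\le d-1$ and $q(0)\ne0$. Since $q(T_1)$ is invertible on $H$, we get $w\in T_1^aH=\Theta_cH$.

For $x$ as in (iii), the vector $c(x)=(h(T_1^bx))_{b<2d}$ lies in a fixed compact subset of $\{c:|c_d|\ge\eps^d\eta\}$. By compactness there are $v_1,\dots,v_s\in H$ such that, for every such $x$, some $j\le s$ satisfies
\begin{equation}\label{net}
p_m(\Theta_{c(x)}v_j-w)<\frac1{2m}.
\end{equation}

For $j=1,\dots,s$, we pass from $T_j$ to $T_{j+1}$ by the move of Lemma~\ref{corner}, with $v_j$, $h$ and $2d$ in place of $w$, $f$ and $d$. We use links relative to $T_j$, $F\cup\{h\}$ and $H+Z$, and their number is at least the order of nilpotency of $T_j$. Each of these moves vanishes on $H+Z$ and leaves the functionals $hT_1^i$ unchanged. The hypotheses of the lemma therefore hold at every step. We obtain $\lambda_j>0$ and $L_j\ge1$ such that
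\[
\lambda_jT_{j+1}^{L_j}=G_j:=\sum_{a+b=2d-1}T_1^av_j\otimes hT_1^b .
\]
Right after this move, we impose the requirement $\|\lambda_jT^{L_j}-G_j\|_m<1/(2mn)$. Since $G_jx=\Theta_{c(x)}v_j$, property (iii) follows from \eqref{net} and Lemma~\ref{limit}.

Let $T'=T_{s+1}$, and let $\Lambda$ be the span of the vectors of all the links used. Property (i) holds because every move vanishes on $Z$. The range of every move lies in $Y+\Lambda$, and each link vector is annihilated by the operator that was current when it was chosen. This gives (ii).
\end{proof}

\subsection{The construction}

Fix a dense sequence $(r_n)_{n\ge1}$ in $X$ and a sequence $(g_t)_{t\ge1}$ in $X_1^*$ separating the points of $X$. Let $B_m=\{x:p_m(x)\le1/m\}$.

We proceed in stages, each consisting of finitely many moves. At the end of stage $n$, the current operator $T$ is nilpotent and we have
\begin{itemize}
\item finite sets $I_1\subset\dots\subset I_n$;
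\item vectors $z_a\in\X_0$, operators $A_a\in\A$ and functionals $\psi_a^{n+1}\in\F$, for $a\in I_n$;
\item vectors $\omega_m\in Z_m:=\spn\{z_a:a\in I_m\}$, for $m\le n$.
\end{itemize}
They satisfy the following conditions.
\begin{enumerate}[(P1)]
\item For $m\le n$, we have $TZ_m\subset Z_m$ and $\omega_m\in r_m+\overline{B_m}$.
\item For $a,b\in I_n$, we have $A_az_a\notin X$, and $A_az_b\in X$ if $b\ne a$.
\item For $a,b\in I_n$ and $i\ge0$, we have $\psi_a^{n+1}(z_b)=\delta_{ab}$ and $\psi_a^{n+1}(T^ir_{n+1})=0$.
\end{enumerate}

When an index $a$ is created, we fix once and for all a set $\E_a$ given by Lemma~\ref{virtual}(c) for $\zeta=A_az_a$. The set $\Psi_a=\{fA_a:f\in\E_a\}$ is equicontinuous. Condition (P2) then implies the following.
\begin{itemize}
\item[$(*)$] For every $a\in I_n$ and every finite set $E\subset X$, there exists $\psi\in\Psi_a$ vanishing on $E$ such that $\psi(z_b)=\delta_{ab}$ for all $b\in I_n$.
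\end{itemize}

We start with $T=0$, $I_0=\emptyset$, $Z_0=\{0\}$ and $\eta_0=1$. Stage $n\ge1$ has three steps.

\smallskip\noindent\emph{Step 1: enlarging $Z_{n-1}$.}
Choose $d\ge2$ with $T^d=0$. Apply Lemma~\ref{fresh}(a) to the operators $T$ and $A_a$, the functionals $\psi_a^n$, and the vectors $r_n$ and $z_a$, where $a\in I_{n-1}$. This gives $W_0,\dots,W_d$. By Lemma~\ref{virtual}(a), applied to the neighbourhood $W_d^{-1}(B_n)$, there exists $\omega\in\X$ with
\[
W_d\omega\in\overline{B_n}\qquad\text{and}\qquad W_0\cdots W_d\,\omega\notin X .
\]
Let $S=W_1+\dots+W_{d-1}$, and make the move $T_0=T+\eps S$. Since $TS=ST=0$ and $S^d=0$, we have $T_0^d=0$. Also $T_0=T$ on $Z_{n-1}$. Put $\omega_n=r_n+W_d\omega$ and $I_n=I_{n-1}\cup\{(n,i):0\le i<d\}$, and define
\[
z_{(n,i)}=T_0^i\omega_n=T^ir_n+\eps^iW_{d-i}\cdots W_d\,\omega,\qquad A_{(n,i)}=W_0\cdots W_{d-1-i}.
\]
Then (P1) holds for $T_0$. Condition (P2) holds because, for $a\in I_{n-1}$,
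\[
A_{(n,i)}z_{(n,j)}=\delta_{ij}\eps^iW_0\cdots W_d\,\omega,\qquad A_{(n,i)}z_a=0,\qquad A_az_{(n,i)}=A_aT^ir_n .
\]
For $a\in I_{n-1}$, condition (P3) from the previous stage gives $\psi_a^n(z_{(n,i)})=\psi_a^n(T^ir_n)=0$. For the new indices $a$, we choose $\psi_a^n\in\Psi_a$ by $(*)$. Thus
\begin{equation}\label{biorth}
\psi_a^n(z_b)=\delta_{ab}\qquad(a,b\in I_n).
\end{equation}

\smallskip\noindent\emph{Step 2: targets and test functionals.}
Let $\Phi$ be the span of the functionals $g_tT_0^i$ and $\psi_a^nT_0^i$, for $t\le n$, $a\in I_n$ and $i\ge0$. It is finite-dimensional. By (P1) and Lemma~\ref{virtual}(b), for each $m\le n$ there exists $w_{n,m}\in X$ such that
\begin{equation}\label{target}
w_{n,m}\in r_m+2B_m\qquad\text{and}\qquad f(w_{n,m})=f(\omega_m)\quad(f\in\Phi).
\end{equation}
Let $Y_m=\spn\{T_0^iw_{n,l}:i\ge0,\ l\le m\}$. For each $a\in I_n$, we use $(*)$ to choose $\psi_a^{n+1}\in\Psi_a$ such that $\psi_a^{n+1}(z_b)=\delta_{ab}$ for $b\in I_n$ and
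\begin{equation}\label{vanish}
\psi_a^{n+1}\text{ vanishes on }Y_n,\text{ on }r_1,\dots,r_n,\text{ and on }T_0^ir_{n+1}\text{ for all }i\ge0 .
\end{equation}
For $m\le n$, let $F_{n,m}$ be the set of the following functionals:
\begin{equation}\label{tests}
g_t-\sum_{a\in I_n}g_t(z_a)\,\psi_a^n\quad(t\le n),\qquad\qquad \psi_a^n-\psi_a^{n+1}\quad(a\in I_n\setminus I_m).
\end{equation}

We claim that every $f\in F_{n,m}$ vanishes on $Y_m+Z_n$. On $Z_n$, this follows from \eqref{biorth} and the choice of the $\psi_a^{n+1}$. Now let $l\le m$ and $i\ge0$. By \eqref{target}, the functionals $g_t$ and $\psi_a^n$ take the same values at $T_0^iw_{n,l}$ as at $T_0^i\omega_l$, and the latter vector lies in $Z_m$. So the functionals of the first kind in \eqref{tests} vanish at $T_0^iw_{n,l}$, and so does $\psi_a^n$ for $a\notin I_m$. Finally, $\psi_a^{n+1}$ vanishes there by \eqref{vanish}. This proves the claim.

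\smallskip\noindent\emph{Step 3: performing the tests.}
Choose $0<\eta_n\le\eta_{n-1}/2$ such that
\begin{equation}\label{eta}
\eta_n\sum_{a\in I_n}|g_t(z_a)|\le\frac1n\qquad(t\le n).
\end{equation}
Let $F=\{g_t,\psi_a^n,\psi_a^{n+1}:t\le n,\ a\in I_n\}$. We go through the pairs $(m,f)$ with $m\le n$ and $f\in F_{n,m}$, \emph{in non-decreasing order of $m$}. For each pair, we apply Proposition~\ref{catch} to the current operator, with
\[
w=w_{n,m},\qquad Y=Y_m+\Lambda',\qquad Z=Z_n,\qquad\eta=\eta_n .
\]
Here $\Lambda'$ is the sum of the spaces $\Lambda$ produced so far during this step.

Let us check the hypotheses. By induction and part (ii) of the proposition, $Y_m+\Lambda'$ is invariant under the current operator and contains the range of its difference with $T_0$. Both properties persist when $m$ increases, since $Y_m\subset Y_{m+1}$ and $T_0Y_{m+1}\subset Y_{m+1}$. The functional $f$ vanishes on $Y_m+Z_n$ by the claim. It vanishes on $\Lambda'$ because $f\in\spn F$.

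Let $T$ be the operator reached at the end of this step. It is nilpotent and agrees with $T_0$ on $Z_n$, so (P1) and (P2) hold. The space
\[
\spn\{T_0^ir_{n+1}:i\ge0\}+Y_n+\Lambda'
\]
contains $r_{n+1}$, is invariant under $T$, and is annihilated by every $\psi_a^{n+1}$. This gives (P3).

If $X$ is a Banach space, we also choose $L$ with $T^L=0$ and impose the requirement $\|T^L\|<n^{-L}$. Stage $n$ is now complete.

\begin{proof}[End of the proof of Theorem~\ref{main}]
Let $T_\infty$ be the operator given by Lemma~\ref{limit}. In the Banach case, the last requirement of each stage shows that it is quasinilpotent.

For each index $a$, the functionals $\psi_a^n$ lie in the equicontinuous set $\Psi_a$. By \eqref{vanish}, they tend to $0$ on a dense set. Hence
\begin{equation}\label{null}
\lim_{n\to\infty}\psi_a^n(x)=0\qquad(x\in X).
\end{equation}

Let $x\ne0$ and $m\ge1$. We claim that for infinitely many $n$ there exists $f\in F_{n,m}$ with $|f(x)|\ge\eta_n$. Suppose on the contrary that, for some $n_0\ge m$, we have $|f(x)|<\eta_n$ for all $n\ge n_0$ and all $f\in F_{n,m}$. For $n\ge n_0$ and $a\in I_n\setminus I_m$, the functionals of the second kind in \eqref{tests}, together with \eqref{null}, give
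\[
|\psi_a^n(x)|\le\sum_{k\ge n}|\psi_a^k(x)-\psi_a^{k+1}(x)|\le\sum_{k\ge n}\eta_k\le2\eta_n .
\]
Fix $t$. For $n\ge\max\{n_0,t\}$, the functionals of the first kind and \eqref{eta} now give
\[
|g_t(x)|\le\eta_n+\sum_{a\in I_m}|g_t(z_a)|\,|\psi_a^n(x)|+\frac2n .
\]
The finite set $I_m$ does not depend on $n$, so the right-hand side tends to $0$ by \eqref{null}. Thus $g_t(x)=0$ for every $t$, which contradicts $x\ne0$.

By the claim, we can choose $n\ge\max\{m,p_{\kappa(m)}(x)\}$ and $f\in F_{n,m}$ with $|f(x)|\ge\eta_n$. Proposition~\ref{catch}(iii) and \eqref{target} then give $\lambda>0$ and $L\ge1$ such that
\[
p_m(\lambda T_\infty^Lx-r_m)\le\frac3m .
\]
Since $m$ is arbitrary and every tail of $(r_m)$ is dense, the set $\{\lambda T_\infty^Lx:\lambda>0,\ L\ge1\}$ is dense in $X$.
\end{proof}

\section{Further remarks on the hypotheses}\label{Sec4}

Products of unbounded length are needed in (C3). Let $X_{AH}$ be the complex Argyros--Haydon space \cite{AH}. It is not reflexive, and each operator on it is a scalar multiple of the identity plus a compact operator. On $X_{AH}^n$, the matrix units give $n-1$ operators satisfying (C1) whose product is not weakly compact. Yet every operator on $X_{AH}^n$ is polynomially compact, so this space satisfies the Invariant Subspace Property \cite{Lom1}.

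Non-reflexivity cannot be removed from our construction. In fact, among spaces isomorphic to their square, the existence of operators like ours characterizes it. We write $\|\cdot\|_e$ for the distance to the compact operators.

\begin{prop}
Let $X$ be a separable infinite-dimensional complex Banach space isomorphic to its square. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $X$ is not reflexive.
\item There exists $T\in L(X)$ such that, for all $x\ne0$, $r\in X$ and $\delta>0$, some polynomial $q$ satisfies $\|q(T)x-r\|<\delta$ and $\|q(T)\|_e<\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (i). The operator $\lambda T_\infty^L$ found at the end of Section~\ref{Sec3} lies within $1/(2mn)$ of one of the finite rank operators $G_j$. This gives (ii).

For the converse we use Lomonosov's inequality \cite{Lom2}. It states that for every proper weakly closed subalgebra $\mathscr R$ of $L(X)$, there are non-zero $x\in X^{**}$ and $y\in X^*$ with $|\langle x,A^*y\rangle|\le\|A\|_e$ for all $A\in\mathscr R$. Apply it to the weakly closed unital algebra generated by an operator $T$. If $X$ is reflexive, then $x\in X$, and (ii) fails for any $r$ with $y(r)\ne0$.
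\end{proof}

The reflexive case thus requires other ideas, such as those of \cite{Claude}, and we do not know whether they can be made independent of the norm.

\begin{problem}
Is there a separable infinite-dimensional Banach space which is isomorphic to its square and satisfies the Invariant Subspace Property? By Theorem~\ref{banach}, it would have to be reflexive.
\end{problem}

All the orbits of a quasinilpotent operator tend to $0$, so the operators of Theorem~\ref{banach} do have non-trivial invariant subsets.

\begin{problem}
Does every separable non-reflexive Banach space isomorphic to its square carry an operator without non-trivial invariant subset?
\end{problem}

For a non-normable space, an isomorphism with the square may lose more and more seminorms when it is iterated. Condition (C2) can then fail for the operators used in Corollary~\ref{shift}.

\begin{problem}
Can a separable non-normable Fr\'echet space with a continuous norm be isomorphic to its square and satisfy the Invariant Subspace Property?
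\end{problem}

\end{document}
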